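\documentclass[12pt]{amsart}

\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cyc}{\mathcal{C}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tp}{\mathsf{T}}

\begin{document}
\title[Kontsevich-Zorich spectra of periodic orbits]{The Kontsevich-Zorich spectra of \\ periodic Teichm\"uller geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the eigenvalues on cohomology of pseudo-Anosov maps with orientable foliations, up to roots of unity and a common sign: every monic reciprocal integer polynomial with a simple dominant root occurs. This classifies the lists of non-zero Kontsevich-Zorich exponents of periodic orbits of the Teichm\"uller flow. In particular, every Salem number is the stretch factor of a map with totally degenerate spectrum.
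\end{abstract}
\maketitle

\section{Introduction}

This note describes all the lists of non-zero Lyapunov exponents that the Kontsevich-Zorich cocycle can have along a periodic orbit of the Teichm\"uller flow. It turns out that the evident arithmetic restrictions are the only ones. For instance, a \emph{totally degenerate} spectrum, that is, one in which all non-trivial exponents vanish, occurs with the stretch factor equal to any given Salem number. By contrast, only two $SL(2,\R)$-invariant ergodic probability measures have this property. They live in genus $3$ and $4$, and were found by Forni \cite{ForniSurvey} and by Forni and Matheus \cite{FM}.

We begin by fixing the terminology. Let $M$ be a closed connected oriented surface of genus $g\geq 2$. An \emph{orientable} quadratic differential is the square $q=\omega^2$ of a non-zero holomorphic $1$-form for some complex structure on $M$. The primitives of $\omega$ make $M$ a translation surface, and $SL(2,\R)$ acts on the moduli space of such differentials through these charts. The \emph{Teichm\"uller flow} is $G_s=\diag(e^s,e^{-s})$, and the \emph{Kontsevich-Zorich cocycle} is the parallel transport of $H^1(M,\R)$ along its orbits. For an ergodic $G_s$-invariant probability measure, the non-negative half of the Lyapunov spectrum of this cocycle has the form
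$$1=\lambda_1>\lambda_2\geq\dots\geq\lambda_g\geq 0 .$$

For the Masur-Veech measures these numbers are positive and distinct, by theorems of Forni \cite{Forni} and of Avila and Viana \cite{AV}. The examples in \cite{ForniSurvey,FM} were a response to a question of Veech: how degenerate can the spectrum be on orbits that are not typical? For $SL(2,\R)$-invariant measures this is now well understood. M\"oller \cite{Moeller}, Aulicino \cite{Aulicino} and Aulicino and Norton \cite{AN} showed that there is no third totally degenerate example, and Filip \cite{Filip} explained all zero exponents in terms of monodromy. These results rely on the action of the whole group, and do not apply to the simplest non-typical orbits, the periodic ones.

An orbit of $G_s$ returns to $q=\omega^2$ at time $\log\theta>0$ exactly when there is a homeomorphism $\phi$ of $M$ which is affine in the charts of $\omega$, with derivative $\pm\diag(\theta,\theta^{-1})$. We call such a $\phi$ an \emph{orientable pseudo-Anosov map} with \emph{stretch factor} $\theta$. The exponents of the periodic orbit are the numbers $\log|\alpha|/\log\theta$, where $\alpha$ runs over the eigenvalues of $\phi^*$ on $H^1(M,\R)$. Roots of unity contribute only zero exponents, which suggests the first half of the next definition.

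\begin{definition}
The \emph{essential polynomial} $P_\phi$ is the characteristic polynomial of $\phi^*$ on $H^1(M,\R)$ with its cyclotomic factors removed. A polynomial $P\in\Z[x]$ is \emph{admissible} if:
\begin{itemize}
\item $P$ is monic and reciprocal, that is, $x^{\deg P}P(1/x)=P(x)$;
\item no root of $P$ is a root of unity;
\item $P$ has a simple root, called \emph{dominant}, whose modulus is strictly larger than that of every other root.
\end{itemize}
\end{definition}

An admissible polynomial has even degree, and its dominant root is real, of modulus $>1$. So $P(-x)$ is admissible whenever $P(x)$ is. The polynomial $P_\phi$ is always admissible. Indeed, $\phi^*$ is integral and symplectic, one of $\pm\theta$ is a simple eigenvalue, and all other eigenvalues have modulus $<\theta$ (see \cite[\S 5]{McMullen}). Our main result is the converse.

\begin{theorem}\label{t.main}
Let $P$ be an admissible polynomial with dominant root $\theta>1$. There are orientable pseudo-Anosov maps $\phi$, on closed surfaces of arbitrarily large genus, with stretch factor $\theta$ and with
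$$P_\phi(x)=P(-x).$$
Thus, up to the substitution $x\mapsto -x$, the essential polynomials of orientable pseudo-Anosov maps are exactly the admissible polynomials.
\end{theorem}

The sign has no effect on the exponents, so we obtain a complete answer to Veech's question for periodic orbits, when the genus is allowed to vary.

\begin{corollary}\label{c.spectra}
Let $\theta>1$ and $1=\lambda_1\geq\dots\geq\lambda_k>0$. The following are equivalent:
\begin{enumerate}
\item some orientable pseudo-Anosov map has stretch factor $\theta$, and the positive exponents of its periodic orbit are exactly $\lambda_1,\dots,\lambda_k$;
\item $\theta^{\lambda_1},\dots,\theta^{\lambda_k}$ are the moduli of the roots outside the closed unit disk, with multiplicity, of some admissible polynomial.
\end{enumerate}
\end{corollary}

Recall that a \emph{Salem number} is an algebraic integer $\theta>1$ of degree at least $4$, conjugate to $\theta^{-1}$, whose remaining conjugates lie on the unit circle.

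\begin{corollary}\label{c.salem}
A number $\theta>1$ is the stretch factor of an orientable pseudo-Anosov map with $\lambda_2=\dots=\lambda_g=0$ if and only if $\theta$ is a Salem number or $\theta+\theta^{-1}\in\Z$. Each such $\theta$ occurs in infinitely many genera.
\end{corollary}

In particular, the periods of the totally degenerate periodic orbits of all genera are bounded away from $0$ if and only if Salem numbers are bounded away from $1$, which is Lehmer's problem for Salem numbers.

Earlier work on the inverse problem has centered on the stretch factor. Fried \cite{Fried} showed that it is a unit whose conjugates, other than $\theta^{\pm1}$, satisfy $\theta^{-1}<|z|<\theta$, and asked whether some power of every such unit is a stretch factor (see \cite[\S 10]{Margalit}). Pankau \cite{Pankau} realized a power of every Salem number. Liechti and Pankau \cite{LP} extended this to units whose conjugates are real or unimodular, which is as far as Thurston's construction \cite{Thurston} can go. Farber \cite{Farber} found Salem stretch factors in every genus. Fried's question concerns one irreducible factor of $P_\phi$ and leaves the others free. Theorem~\ref{t.main} answers it \emph{a fortiori}, but its point is that all the factors are prescribed. The cyclotomic factors cannot be avoided: by a counting argument of Baik, Rafiqi and Wu \cite{BRW}, for $g\geq10$ most of the candidate polynomials of degree $2g$ do not occur in genus $g$.

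The closest model for our statement is the spectral conjecture of Boyle and Handelman \cite{BH} on the non-zero spectra of primitive matrices, proved over $\Z$ by Kim, Ormes and Roush \cite{KOR}. Theorem~\ref{t.main} is an analogue for surface maps, with roots of unity playing the role of the zero eigenvalues.

The note is organized as follows. In \S 2 we attach a pseudo-Anosov map to a matrix of polynomials satisfying a positivity condition and a symmetry condition, and we compute its spectrum. In \S 3 we find a matrix with prescribed determinant that satisfies the first condition, and in \S 4 we make it satisfy the second one as well. The proofs are completed in \S 5.

\smallskip
{\bf Sources of the method:} The maps of \S 2 are products of a rotation and a few Dehn twists. This device goes back to Penner \cite{Penner} and appears in work of Hironaka \cite{Hironaka} and of Liechti and Strenner \cite{LS}; the flat structures adapt those of \cite{Thurston}. The use of polynomial matrices, of the products $\prod(1-t^n)^{p_n}$ and of truncated power series in \S 3 is taken from \cite{KOR}. No theorem from these papers is needed below.

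\section{Thurston's construction revisited}

\begin{definition}
Let $N\geq1$, and let $D$ be an odd integer. A \emph{strip matrix} is a matrix polynomial
$$H(t)=(1+t^D)I_N-\sum_{n=1}^{D-1}B_nt^n$$
such that:
\begin{itemize}
\item[(a)] the $B_n$ have non-negative integer entries, and $B_{D-n}=B_n^{\tp}$;
\item[(b)] for some $n$, all entries of $B_n$ and of $B_{n+1}$ are positive.
\end{itemize}
\end{definition}

\begin{theorem}\label{t.strip}
Let $H$ be a strip matrix and let $\theta>1$. Suppose that there are vectors $u,v$ with positive entries such that $H(1/\theta)u=0$ and $v^{\tp}H(1/\theta)=0$. Then there are a closed connected translation surface $M$ and an affine homeomorphism $\phi$ of $M$ with derivative $-\diag(\theta,\theta^{-1})$ such that:
\begin{enumerate}
\item apart from roots of unity, the eigenvalues of $\phi^*$ on $H^1(M,\R)$ are the roots of $\det H(-x)$, with the same multiplicities;
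\item if $(B_n)_{11}>0$ for $\ell$ consecutive values of $n$, then $H_1(M,\Z)$ has an automorphism of finite order greater than $\ell$.
\end{enumerate}
\end{theorem}

We first build $M$ out of squares. Let $E$ be a finite set which contains, for all $i,j\in\{1,\dots,N\}$ and every \emph{even} $n\in(0,D)$, exactly $(B_n)_{ij}$ elements $e$ marked by $(i(e),j(e),n(e))=(i,j,n)$. A \emph{label} is a pair $(i,m)\in\{1,\dots,N\}\times\Z/D\Z$. For each $e\in E$ and $m\in\Z/D\Z$, take a copy $S(e,m)$ of the unit square.
\begin{itemize}
\item Its horizontal sides point to the right and have the label $(i(e),m)$.
\item Its vertical sides point up and have the label $(j(e),m+n(e))$.
\item Its bottom and right sides are \emph{entrances}; its top and left sides are \emph{exits}.
\end{itemize}
The two labels of a square have different second coordinates. The squares carrying the label $(i,m)$ are indexed by the disjoint union
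$$E_i=\{e: i(e)=i\}\sqcup\{e:j(e)=i\},$$
which does not depend on $m$. Choose a cyclic order on each $E_i$. For every label, glue the exit of each square carrying it to the entrance of the next one, using the sides with that label and respecting their directions.

Entrances agree with the boundary orientation of the square and exits are opposite to it, so the result is a closed oriented surface $M$. It is connected: by (b), there is an $n$ such that, for all $i,j,m$, the label $(i,m)$ shares a square with $(j,m+n)$ and a square with $(j,m+n+1)$. The maps $S(e,m)\to S(e,m+1)$ define a homeomorphism $\rho$ of $M$ with $\rho^D=\mathrm{id}$.

Let $\Sigma$ be the set of vertices. We call the edges with label $C$ the \emph{rungs} of $C$. The squares carrying the label $C$, glued along these rungs, form an annulus, the \emph{strip} $C$, whose interior is embedded in $M$. Let $\gamma_C$ be the boundary loop of this annulus through the initial points of the rungs, directed from entrances to exits. It runs up the left side of each square in which $C$ is the horizontal label, and backwards along the bottom side of each square in which $C$ is the vertical label.

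A function $h$ on the set of labels, with values in $\R$ or $\R^2$, defines a cellular cocycle $\xi_h$, which gives each edge the value of $h$ at its label. Since $\Sigma$ is the $0$-skeleton, the map $h\mapsto \xi_h$ is an injection into the cohomology of $(M,\Sigma)$. We write $\xi_C$ when $h$ is the indicator function of $C$. As $D$ is odd and $(B_n)_{ji}=(B_{D-n})_{ij}$, the description of $\gamma_C$ gives
\begin{equation}\label{e.core}
\xi_h(\gamma_{(i,m)})=\sum_{j=1}^N\sum_{n=1}^{D-1}(-1)^n(B_n)_{ij}\,h(j,m+n).
\end{equation}

We say that an $\R^2$-valued function $h$ is \emph{positive} if $\det(h(C),h(C'))>0$ whenever $C$ and $C'$ are the horizontal and vertical labels of a square. We can then turn that square into the parallelogram spanned by $h(C)$ and $h(C')$. All gluings become translations, and we obtain a translation surface $M(h)$.

\begin{lemma}\label{l.cut}
Let $h,h'$ be positive functions which agree except at one label $C$, where $h'(C)=h(C)-\xi_h(\gamma_C)$. There is a homeomorphism $\tau$ of $M$, fixing $\Sigma$, which is an isomorphism of translation surfaces $M(h')\to M(h)$ and satisfies
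$$\tau^*\xi=\xi-\xi(\gamma_C)\,\xi_C\qquad\text{for all }\xi\in H^1(M,\Sigma;\R).$$
\end{lemma}

\begin{proof}
Put $z=h(C)$, $z'=h'(C)$ and $w=\xi_h(\gamma_C)$. Develop the universal cover of the strip $C$ in the plane. The loop $\gamma_C$ contains no rung of $C$, so for both structures it develops to the same polygonal line $\Gamma$, which is invariant under translation by $w$.

Positivity says that $\det(z,s)>0$ and $\det(z',s)>0$ for every directed segment $s$ of $\Gamma$. Hence $\Gamma$ meets each line parallel to $z$ exactly once, and the strip of $M(h)$ develops bijectively onto $\Gamma+[0,1]z$, the closed region between $\Gamma$ and $\Gamma+z$. Likewise the strip of $M(h')$ develops onto the closed region between $\Gamma$ and $\Gamma+z'$. Since $z'=z-w$, we have $\Gamma+z'=\Gamma+z$, so these regions are equal.

Dividing by $w$, we get an isomorphism of the two flat annuli. It is the identity on the boundary, because $p+z'\equiv p+z$ modulo $w$ for $p\in\Gamma$. Extend it by the identity to a map $\tau$. This map sends each rung of $C$ to a path homotopic to a reversed copy of $\gamma_C$ followed by that rung, and it fixes all other edges. The formula for $\tau^*$ follows.
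\end{proof}

\begin{proof}[Proof of Theorem \ref{t.strip}]
For $m\in\Z$, set
$$Z_i(m)=(\theta^mv_i,\,-\theta^{-m}u_i)\in\R^2.$$
By (a), $H(\theta)=\theta^DH(1/\theta)^{\tp}$, so $H(\theta)v=0$. Together with $H(1/\theta)u=0$, this gives
\begin{equation}\label{e.rec}
Z_i(0)+Z_i(D)=\sum_{j,n}(B_n)_{ij}Z_j(n).
\end{equation}
We claim that, for every $m\in\Z$,
\begin{equation}\label{e.pos}
(B_n)_{ij}>0\quad\Longrightarrow\quad\det\big(Z_i(m),Z_j(m+n)\big)>0 .
\end{equation}
The determinant equals $\theta^nu_iv_j-\theta^{-n}u_jv_i$, so the claim is clear for $i=j$. Let $i\neq j$. By (b), the diagonal entries of $H(1/\theta)$ are smaller than $1$. The $i$-th row of $H(1/\theta)u=0$ then shows that $\theta^{-n}u_j<u_i$, and the $j$-th column of $v^{\tp}H(1/\theta)=0$ shows that $\theta^{-n}v_i<v_j$. The product of these inequalities is \eqref{e.pos}.

For $\nu=0,1$, define a function $h^\nu$ on labels by
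$$h^\nu(i,\,m \bmod D)=(-1)^mZ_i(m),\qquad \nu\leq m<\nu+D .$$
Both functions are positive. Indeed, consider a square with labels $(i,m)$ and $(j,m+n)$, where $n$ is even and $\nu\leq m<\nu+D$. If $m+n<\nu+D$, the relevant determinant is the one in \eqref{e.pos}. Otherwise put $m'=m+n-D$. Then $m+m'$ is odd, so the relevant determinant is $\det(Z_j(m'),Z_i(m'+D-n))$. It is positive by \eqref{e.pos}, since $(B_{D-n})_{ji}>0$.

The functions $h^0$ and $h^1$ differ only at the labels $(i,0)$. There, \eqref{e.core} and \eqref{e.rec} give
$$h^1(i,0)=-Z_i(D)=h^0(i,0)-\xi_{h^0}(\gamma_{(i,0)}).$$
No square carries two of these labels. We may therefore change them one at a time: the intermediate functions are positive, and their values on the loops $\gamma_{(i,0)}$ do not change. Lemma~\ref{l.cut} yields an isomorphism $\tau:M(h^1)\to M(h^0)$ with
\begin{equation}\label{e.tau}
\tau^*\xi=\xi-\sum_{i=1}^N\xi(\gamma_{(i,0)})\,\xi_{(i,0)}.
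\end{equation}
On the other hand, $h^1(i,m+1)=-\diag(\theta,\theta^{-1})\,h^0(i,m)$ for every label. So $\rho:M(h^0)\to M(h^1)$ is affine, with derivative $-\diag(\theta,\theta^{-1})$. We take $\phi=\tau\circ\rho$, on the translation surface $M(h^0)$.

To prove (1), let $V\subset H^1(M,\Sigma;\R)$ be the space of all the $\xi_h$. It is invariant under $\rho^*$ and $\tau^*$. By \eqref{e.tau}, $\phi^*$ acts on the quotient by $V$ as $\rho^*$ does, hence with finite order. Write an element of $V$ as $(h_0,\dots,h_{D-1})$, where $h_m=(h(i,m))_i\in\R^N$. By \eqref{e.core} and \eqref{e.tau},
$$\phi^*(h_0,\dots,h_{D-1})=\Big(h_1,\dots,h_{D-1},\;h_0-\sum_n(-1)^nB_nh_n\Big).$$
This is a block companion matrix, with characteristic polynomial
$$\det\Big((x^D-1)I_N+\sum_n(-x)^nB_n\Big)=(-1)^N\det H(-x).$$
Finally, $H^1(M,\Sigma;\R)\to H^1(M,\R)$ is onto. Its kernel is a quotient of $H^0(\Sigma,\R)$, on which $\phi$ acts by a permutation. This proves (1).

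To prove (2), suppose that $\rho$ acts on $H_1(M,\Z)$ with order at most $\ell$. One of the $\ell$ given values of $n$ is a multiple of this order, so $\gamma_{(1,0)}$ is homologous to $\gamma_{(1,n)}$. But by \eqref{e.core} the class $\xi_{(1,n)}$ takes the value $\pm(B_n)_{11}\neq0$ on the first loop and $0$ on the second, a contradiction.
\end{proof}

For example, the product of Lehmer's polynomial with $(1-t+t^2)(1+t^5)$ is the $1\times1$ strip matrix $1-t^6-t^7-t^{10}-t^{11}+t^{17}$. It gives a totally degenerate periodic orbit through a surface made of $34$ parallelograms. By Descartes' rule of signs, a $1\times 1$ strip matrix has at most two positive roots, so $N=1$ cannot suffice in general. We shall see that $N=2$ always does.

\section{Positivity}

From now on $P$ is admissible, with dominant root $\theta>1$. Thus $P(0)=1$, the number $1/\theta$ is a simple root of $P$, and it is the only root in the disk $|t|\leq1/\theta$. Let $\Cyc$ be the multiplicative group of rational functions generated by the polynomials $1-t^n$, $n\geq1$. It contains the polynomials $1+t^n$. Its elements are positive on $[0,1)$, and their zeros and poles in $\mathbb{C}$ are roots of unity.

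We first show that, after multiplication by an element of $\Cyc$, the polynomial $P$ is close to a power series with only one positive coefficient.

\begin{lemma}\label{l.approx}
There are a radius $r\in(1/\theta,1)$, an integer $k_0\geq1$, a series $A(t)=\sum_{n\geq1}A_nt^n$, and polynomials $Q_T\in P\cdot\Cyc$, for $T\geq1$, such that:
\begin{enumerate}
\item the $A_n$ are bounded non-negative integers, $A_n\geq1$ for $n\geq k_0$, and $A(1/\theta)=1$;
\item $Q_T(1)=0$ and $Q_T\equiv1-A \pmod{t^{T+1}}$;
\item $Q_T\to1-A$ uniformly on the disk $|t|\leq r$, as $T\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k_0$ with $\sum_{n\geq k_0}\theta^{-n}\leq1$. The greedy expansion in base $\theta$ writes $1-\sum_{n\geq k_0}\theta^{-n}$ as $\sum_{n\geq1}d_n\theta^{-n}$, with integers $0\leq d_n<\theta$. Put $A_n=d_n$ for $n<k_0$, and $A_n=d_n+1$ for $n\geq k_0$. This gives (1).

If $|t|\leq1/\theta$ and $A(t)=1$, then $t^n=\theta^{-n}$ for all $n\geq k_0$, so $t=1/\theta$. Moreover $A'(1/\theta)>0$. Hence $f=(1-A)/P$ is holomorphic and has no zeros on a neighborhood of a disk $|t|\leq R$, for some $R\in(1/\theta,1)$.

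The Taylor series of $f$ lies in $1+t\Z[[t]]$, so it has a formal expansion $\prod_{n\geq1}(1-t^n)^{p_n}$ with $p_n\in\Z$. The coefficient of $t^m$ in $-tf'/f$ is $\sum_{n|m}np_n$, and by Cauchy's estimate it is $O(R^{-m})$. M\"obius inversion gives $p_n=O(R^{-n})$. Therefore, for any fixed $r\in(1/\theta,R)$, the product converges to $f$ uniformly on $|t|\leq r$.

Given $T$, let $K=1+\sum_{n\leq T}|p_n|$, and let $T'>T$ be a multiple of $T!$ so large that $Kr^{T'}\leq1/T$. Then
$$Q_T(t)=P(t)\,(1-t^{T'})^K\prod_{n\leq T}(1-t^n)^{p_n}$$
is a polynomial satisfying (2) and (3).
\end{proof}

The coefficients of $Q_T$ beyond degree $T$ may have either sign. The next lemma absorbs them into a $2\times2$ determinant.

\begin{lemma}\label{l.abc}
There are a polynomial $Q\in P\cdot\Cyc$ with $Q(1)=0$, an integer $k\geq1$, and polynomials $a,b,c$ with non-negative integer coefficients, such that
$$Q=(1-a)(1-b)-c.$$
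Moreover $a(0)=b(0)=0$, $t^2$ divides $c$, and the coefficients of $t^k$ and $t^{k+1}$ are positive in both $a$ and $b$.
\end{lemma}

\begin{proof}
Since $A(r)>1$, we can fix $L\geq2k_0$ so large that
$$a(t)=\sum_{n\leq3L}A_nt^n-t^L$$
satisfies $a(r)>1$. The coefficients of $a$ are non-negative. They are positive in the degrees $k=2L$ and $k+1$, and in all degrees $k_0\leq n<2k_0$.

Let $s\in(0,r)$ solve $a(s)=1$, and write $1/(1-a)=\sum U_nt^n$, with $U_n=0$ for $n<0$. Then $U_n\geq0$ for all $n$, and $U_n\geq1$ for $n\geq k_0$. As $a$ involves two consecutive powers of $t$, the root $s$ of $1-a$ is simple and is the only one in the disk $|t|\leq s$. So $U_ns^n$ has a positive limit, and there are $\kappa_1,\kappa_2>0$ with
$$U_n\leq\kappa_2s^{-n}\quad(n\geq0),\qquad U_n\geq\kappa_1s^{-n}\quad(n\geq k_0).$$

Let $Q=Q_T$ with $T>2L+1$. Put $\varepsilon=1-A-Q=\sum_{j>T}\varepsilon_jt^j$ and
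$$\beta=1-\frac{Q}{1-a}=\frac{A-a+\varepsilon}{1-a}=\sum_{n\geq1}\beta_nt^n\in\Z[[t]].$$
The series $A-a-t^L$ has non-negative coefficients. For $n\leq T$, it follows that $\beta_n\geq U_{n-L}\geq0$; in particular $\beta_k,\beta_{k+1}\geq1$. For $n>T$, it follows that
$$\beta_n\geq U_{n-L}-\sum_j|\varepsilon_j|\,U_{n-j}\geq s^{-n}\Big(\kappa_1s^L-\kappa_2\sum_j|\varepsilon_j|s^j\Big).$$
Because $s<r$, Lemma~\ref{l.approx}(3) and Cauchy's estimate show that the last sum tends to $0$ as $T\to\infty$. We fix $T$ so large that all $\beta_n$ are non-negative.

Choose $n_1>\max(\deg Q,3L)$, and set $b=\sum_{n<n_1}\beta_nt^n$ and $c=(1-a)(1-b)-Q$. Since $Q=(1-a)(1-\beta)$, we have $c=(1-a)(\beta-b)$, so $t^{n_1}$ divides $c$. We also have $c=ab+(1-a-b-Q)$, where the bracket has degree less than $n_1$. Thus $c$ is the part of $ab$ of degree at least $n_1$, and its coefficients are non-negative.
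\end{proof}

\section{Symmetries}

The matrix
\begin{equation}\label{e.F0}
F_0(t)=\begin{pmatrix}1-a&-c/t\\-t&1-b\end{pmatrix}
\end{equation}
has determinant $Q$, and $I_2-F_0$ has non-negative coefficients and vanishes at $t=0$. What it lacks is the symmetry $t^DH(1/t)^{\tp}=H(t)$ of a strip matrix. We shall join $F_0(t)$ to its mirror image $F_0(1/t)^{\tp}$ by a family of matrices which depends on a second variable $\sigma$, and whose determinant acquires only harmless factors.

Here we use the reciprocity of $P$. It implies that $Q(1/t)=\pm t^{-d}Q(t)$, where $d=\deg Q$, since the generators of $\Cyc$ satisfy identities of the same kind.

\begin{lemma}\label{l.family}
There is a matrix $F(\sigma,t)=\sum_{j=0}^7\sigma^jF_j(t)$ over $\Z[\sigma,t^{\pm1}]$, with $F_0$ as in \eqref{e.F0}, such that:
\begin{enumerate}
\item $\sigma^7F(1/\sigma,1/t)^{\tp}=F(\sigma,t)$;
\item $\det F(\sigma,t)=Q(t)\,(1\pm\sigma t^{-d})(1-\sigma)^2(1+\sigma)^{11}$;
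\item all entries of $F_0(1),\dots,F_7(1)$ are negative integers.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the matrix
$$Y(\sigma,t)=\begin{pmatrix}\sigma&1\\1+\sigma&1+\sigma\end{pmatrix}
\begin{pmatrix}1+\sigma&b(t)-2\\0&1+\sigma\end{pmatrix}
\begin{pmatrix}1+\sigma&0\\\sigma(a(1/t)-2)&1+\sigma\end{pmatrix},$$
which has degree $3$ in $\sigma$. Put $Y^\dagger(\sigma,t)=\sigma^3Y(1/\sigma,1/t)^{\tp}$ and
$$\Delta=\diag\big(Q(t)+\sigma Q(1/t),\,-1-\sigma\big).$$
We define
$$F=\diag(1,t)\;Y^\dagger\Delta\,Y\;\diag(1,t^{-1}).$$
Property (1) holds because $\sigma\Delta(1/\sigma,1/t)=\Delta(\sigma,t)$. Property (2) follows from $\det Y=(\sigma-1)(1+\sigma)^5$ and $\det Y^\dagger=(1-\sigma)(1+\sigma)^5$.

Reading off the coefficients of $\sigma^0$ and $\sigma^3$ in $Y$, we find that the value of $Y^\dagger\Delta Y$ at $\sigma=0$ is
$$\begin{pmatrix}1&a-1\\0&1\end{pmatrix}\begin{pmatrix}Q&0\\0&-1\end{pmatrix}\begin{pmatrix}0&1\\1&b-1\end{pmatrix}=\begin{pmatrix}1-a&-c\\-1&1-b\end{pmatrix}.$$
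Hence $F(0,t)$ is the matrix \eqref{e.F0}.

Finally, $Q(1)=0$, so the $(i,j)$ entry of $F(\sigma,1)$ is
$$-(1+\sigma)\,\sigma^3Y_{2i}(1/\sigma,1)\,Y_{2j}(\sigma,1).$$
Since $a(1),b(1)\geq2$, both entries in the second row of $Y(\sigma,1)$ are at least $(1+\sigma)^3$, coefficient by coefficient. So each entry of $F(\sigma,1)$ is at most $-(1+\sigma)^7$, coefficient by coefficient. This is (3).
\end{proof}

The coefficients of $F_1,\dots,F_7$ have no particular sign, but their sums are negative. We now substitute a high power of $t$ for $\sigma$, and average the coefficients by means of an element of $\Cyc$. For a multiple $W$ of $k(k+1)$, set
$$\Pi(t)=\frac{(1-t^W)^2}{(1-t^k)(1-t^{k+1})},\qquad H(t)=\Pi(t)\,F(t^W,t).$$

\begin{lemma}\label{l.smooth}
For all large $W$, the matrix $H$ is a strip matrix with $D=9W-2k-1$, and $\det H\in P\cdot\Cyc$. There is an $n_0$, independent of $W$, such that all entries of $B_n$ are positive for $n_0\leq n\leq D-n_0$.
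\end{lemma}

\begin{proof}
The number $W$ is even, so $D$ is odd. The function $\Pi$ is a reciprocal polynomial of degree $2W-2k-1$. By Lemma~\ref{l.family}(1), we get $t^DH(1/t)^{\tp}=H(t)$. For large $W$, $H$ is a polynomial with $H(0)=F_0(0)=I_2$, and $\det H\in P\cdot\Cyc$ by Lemma~\ref{l.family}(2). It remains to determine the signs in the coefficient $H_n$ of $t^n$, and by symmetry we may assume that $1\leq n\leq D/2$.

Put $\kappa=k(k+1)$ and
$$w(t)=\frac1{(1-t^k)(1-t^{k+1})}=\sum_{n\in\Z}w_nt^n,$$
with $w_n=0$ for $n<0$. Since $k$ and $k+1$ are coprime, $w_n=\max(n,0)/\kappa+O(1)$. Here and below, the implied constants are independent of $n$ and $W$. The coefficient of $t^n$ in $\Pi$ is therefore
$$w_n-2w_{n-W}+w_{n-2W}=\Lambda(n)/\kappa+O(1),$$
where $\Lambda(n)=\max(0,\min(n,2W-n))$. The function $\Lambda$ is $1$-Lipschitz and the Laurent polynomials $F_j$ are fixed, so
$$H_n=\frac1\kappa\sum_{j=0}^7\Lambda(n-jW)\,F_j(1)+O(1).$$
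For $0\leq n\leq8W$ we have $\sum_{j=0}^7\Lambda(n-jW)=\min(n,W)$. By Lemma~\ref{l.family}(3), each entry of $H_n$ is then at most $-\min(n,W)/\kappa+O(1)$. Hence there is an $n_0$ such that all entries of $H_n$ are negative whenever $W\geq n_0$ and $n_0\leq n\leq D/2$.

For $n<n_0$ and $W$ large, $H_n$ is the coefficient of $t^n$ in $wF_0$. The off-diagonal entries of $wF_0$ have non-positive coefficients. The first diagonal entry is
$$w\cdot(1-a)=1-w\cdot\big(t^{2k+1}+a-t^k-t^{k+1}\big).$$
By Lemma~\ref{l.abc}, the bracket has non-negative coefficients. The same holds with $b$ in place of $a$. So $H_n$ has non-positive entries for $1\leq n<n_0$.
\end{proof}

\section{The examples}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $H$ be the $2\times2$ strip matrix of Lemma~\ref{l.smooth}, with entries $H_{ij}$. Its determinant lies in $P\cdot\Cyc$, so it is positive on $[0,1/\theta)$ and vanishes at $1/\theta$. The entries $H_{12}$ and $H_{21}$ are negative for $t>0$. Therefore
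$$H_{11}H_{22}=\det H+H_{12}H_{21}>0\qquad\text{on }(0,1/\theta].$$
As $H_{11}(0)=1$, we conclude that $H_{11}(1/\theta)>0$. The vectors $u=(-H_{12},H_{11})^{\tp}$ and $v=(-H_{21},H_{11})^{\tp}$, evaluated at $1/\theta$, thus have positive entries. They satisfy $H(1/\theta)u=0$ and $v^{\tp}H(1/\theta)=0$.

Theorem~\ref{t.strip} gives an affine map $\phi$ with derivative $-\diag(\theta,\theta^{-1})$ on a closed connected translation surface $M$. Apart from roots of unity, its eigenvalues on $H^1(M,\R)$ are the roots of $\det H(-x)$, that is, the roots of $P(-x)$, with their multiplicities. Hence $P_\phi(x)=P(-x)$.

Finally, $(B_n)_{11}>0$ for $n_0\leq n\leq D-n_0$, and the finite orders of elements of $GL(2g,\Z)$ are bounded in terms of $g$. By Theorem~\ref{t.strip}(2), the genus of $M$ tends to infinity with $W$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c.spectra} and \ref{c.salem}]
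The positive exponents of the orbit of $\phi$ are the numbers $\log|\alpha|/\log\theta$, where $\alpha$ runs over the roots of $P_\phi$ with $|\alpha|>1$. These moduli are unchanged by $x\mapsto-x$. So Corollary~\ref{c.spectra} follows from the admissibility of $P_\phi$ and from Theorem~\ref{t.main}.

If $\lambda_2=\dots=\lambda_g=0$, then $P_\phi$ has only two roots off the unit circle. The conjugates of $\theta$ other than $\theta^{\pm1}$ are then unimodular. Since $\theta$ is a unit, $\theta^{-1}$ must be a conjugate. So $\theta$ is a Salem number, or is quadratic with $\theta+\theta^{-1}\in\Z$. Conversely, the minimal polynomial of such a number is admissible and has a single root outside the closed unit disk, and Theorem~\ref{t.main} applies to it.
\end{proof}

We end with two questions that the construction leaves open. First, our maps reverse the orientations of their invariant foliations, so their dominant eigenvalue is $-\theta$. This is immaterial for the Kontsevich-Zorich spectrum, but we do not know whether the sign in Theorem~\ref{t.main} can be chosen at will. Second, we have no useful bound for the least genus in which a given admissible polynomial occurs.

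\end{document}
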